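\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\uk}{\underline k}
\newcommand{\ok}{\overline k}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{Maximum principle with critical data and H\"older continuity\\
for quasilinear SPDEs with rough gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasilinear parabolic SPDEs with measurable coefficients and gradient
noise, under the stochastic parabolicity condition alone. We prove a maximum
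principle on an arbitrary bounded open set, for all moments, with free terms in
scaling-critical Lorentz spaces. The Lorentz index cannot be improved. For
subcritical free terms the uniform norm can be replaced by a H\"older norm with a
deterministic exponent. This is a De Giorgi--Nash--Moser theorem with no regularity
assumption on the noise coefficients. For the $p$-th moment the exponent is
$c/(1+p)$, which is optimal up to a factor $\log p$.
\end{abstract}

\section{Introduction}

Solutions of deterministic parabolic equations in divergence form with measurable
coefficients obey a maximum principle and are H\"older continuous \cite{AS,Mo}. We
consider both properties for the equation
\begin{equation}\label{e0}
du=\Big(\dv\big[a\nabla u+g(t,x,u,\nabla u)\big]+f(t,x,u,\nabla u)\Big)dt
+\sum_{i\ge1}h_i(t,x,u,\nabla u)\,dB^i,\qquad u_0=\xi,
\end{equation}
on $Q=(0,T)\times\cO$, where $\cO\subset\R^d$ is bounded and open. Let $\lambda$ be
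the ellipticity constant of $a$, and let $\alpha,\beta$ be the Lipschitz constants
of $g,h$ in $\nabla u$. The parabolicity condition is $\alpha+\beta^2/2<\lambda$.

Continuing \cite{DMS1,DMS2}, Denis and Matoussi \cite{DM} estimated
$E\|(u-M)^+\|_\infty^p$ when $u$ lies below an It\^o process $M$ on $\partial\cO$.
They assume that $p\ge2$, that $\partial\cO$ is Lipschitz, and that
$\alpha+\beta^2/2+72\beta^2<\lambda$. Dareiotis and Gerencs\'er \cite{DG1} reached
all $p>0$ under parabolicity alone, for the linear Dirichlet problem in a Lipschitz
domain. Nonlinear and degenerate versions are in \cite{Ge,DGe,Qi}. To our knowledge
all these proofs need free terms that are subcritical for the parabolic scaling. Our
first result removes this restriction and all regularity of the boundary. The
notation is explained in Section \ref{prelim}.

\begin{Th}\label{max}
Assume {\bf (H)}, and let $\cO$ be any bounded open set. Let
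$dM=b\,dt+\varsigma\cdot dB$ be a real It\^o process and $u$ a local solution of
\eqref{e0} with $u\le M$ on $\partial\cO$. Then for every $p>0$,
\[
E\|(u-M)^+\|_{\infty}^p\le k\,E\Big(\|(\xi-M_0)^+\|_\infty^p+[(f^M)^+]_1^p
+[g^M]_2^p+[h^M]_2^p\Big),
\]
where $f^M=f(\cdot,M,0)-b$, $g^M=g(\cdot,M,0)$ and $h^M=h(\cdot,M,0)-\varsigma$.
The constant $k$ depends only on $p,T,\cO$ and the structure constants.
\end{Th}

In the simplest case, $[\cdot]_1$ and $[\cdot]_2$ are the norms of the Lorentz spaces
$L^{(d+2)/2,1}(Q)$ and $L^{d+2,1}(Q)$. In general they are mixed-norm versions of
these. They are dominated by the norms used in \cite{DM} for any $\theta>0$, and by
those of \cite{DG1}. The second Lorentz index cannot be raised, even for $h$
(Proposition \ref{sharp1}).

Less is known about continuity. H\"older estimates hold when the noise does not
contain $\nabla u$ \cite{KNP,HWW}. With measurable gradient noise, \cite{DG2} proves
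almost sure continuity at each fixed point, which does not give continuous paths.
Agresti, Sauerbrey and Veraar \cite{ASV} obtain H\"older paths when the noise
coefficients are $C^{3+\delta}$ in space, with a random exponent. They list three
open problems: rough noise, a uniform exponent, and moment bounds. Our second result
answers all three. It shows that the data which control the uniform norm in
\cite{DM} also control a H\"older norm.

\begin{Th}\label{holder}
Assume {\bf (H)}. Let $\theta\in(0,\theta_*]$, $\delta_0\in(0,1]$, and put
$N^0=N_\theta(|g^0|+|h^0|,|f^0|)$. There is $c>0$ such that the following holds for
every $p>0$, with $\gamma_p=c/(1+p)$, and every local solution $u$ of \eqref{e0}.
\begin{enumerate}
\item[(i)] If $\cO'\Subset\cO$ is open and $Q'\subset(0,T]\times\cO'$ is compact,
then
\[
E\|u\|^p_{C^{\gamma_p}(Q')}\le k\,E\big(\|u\|_{L^2((0,T)\times\cO')}+N^0\big)^p .
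\]
The set $Q'$ may meet $\{t=0\}$ if $\|\xi\|_{C^{\delta_0}(\cO')}$ is added inside
the bracket. If $N^0<\infty$ a.s., then $u\in C^{c/2}(Q')$ a.s.
\item[(ii)] Suppose that $|B_R(y)\setminus\cO|\ge c_0|B_R|$ for all $y\notin\cO$ and
$R\le1$, as is the case for Lipschitz domains. If $u\in V(\cO)$ a.s., and $\xi$ is
extended by zero outside $\cO$, then
\[
E\|u\|^p_{C^{\gamma_p}([0,T]\times\overline\cO)}\le
k\,E\big(\|\xi\|_{C^{\delta_0}(\R^d)}+N^0\big)^p .
\]
\item[(iii)] If only $[f^0]_1+[g^0]_2+[h^0]_2<\infty$ a.s., then $u$ is a.s.\
continuous on $(0,T]\times\cO$.
\end{enumerate}
The constant $c$ depends only on the structure constants, $\theta$, $\delta_0$ and,
in (ii), $c_0$. The constant $k$ also depends on $p$, $T$ and the sets.
\end{Th}

No exponent works for all moments: an example forces $\gamma_p=O(\log p/p)$
(Proposition \ref{sharp2}). We do not close this logarithmic gap.

Several tools come from earlier work. The combination of Moser's iteration with
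Lenglart's inequality is taken from \cite{DG1}. The logarithmic estimate of
Section \ref{growthsec} goes back to \cite{Mo}, and for SPDEs to \cite{DG2}. The main
new step is Lemma \ref{step}. The oscillation over a cylinder is not known at the
bottom of that cylinder, so it cannot be iterated in an adapted way. We iterate
instead the oscillations at one time over all larger balls. Envelopes of this kind
are familiar for nonlocal equations \cite{Si}. Bad scales are allowed provided that
they are rare, as in Krylov's square root law, which is used for boundary regularity
with smooth coefficients in \cite{Kr,Ge}.

Section \ref{prelim} contains the hypotheses and a reduction to linear equations.
Section \ref{unif} gives the estimates of the uniform norm. Theorem \ref{max} is
proved in Section \ref{maxsec} and Theorem \ref{holder} in Section \ref{holsec}.
Section \ref{opt} presents the two examples. The Appendix collects the auxiliary
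lemmas.

\section{Preliminaries}\label{prelim}

\subsection{$L^{r,q}$-spaces}

We write $\|\cdot\|$ for the $L^2_x$ norm and $\|\cdot\|_{r,q}$ for the
$L^q_tL^r_x$ norm. Suprema and oscillations in $x$ are essential ones. H\"older norms
refer to the distance $|t-s|^{1/2}+|x-y|$. Put
\[
\|w\|_V^2=\sup_t\|w_t\|^2+\int\|\nabla w_t\|^2dt,\qquad
V(\cO)=L^\infty(0,T;L^2(\cO))\cap L^2(0,T;H^1_0(\cO)).
\]
A pair $(r,q)\in(1,\infty)^2$ is \emph{critical} if $\frac d{2r}+\frac1q=1$. Fix any
two critical pairs $(r_1,q_1)$ and $(r_2,q_2)$, possibly equal. For small $|\theta|$
define
\[
\|F\|_{(\theta)}=\inf_{F=F_1+F_2}\sum_{i=1,2}
\|F_i\|_{\frac{r_i}{1-\theta},\frac{q_i}{1-\theta}},\qquad
N_\theta(\Gamma,\varphi)=\|\Gamma^2\|_{(\theta)}^{1/2}+\|\varphi\|_{(\theta)},
\]
\[
[F]_1=\int_0^\infty\|\one_{\{|F|>s\}}\|_{(0)}\,ds,\qquad
[F]_2=\int_0^\infty\|\one_{\{|F|>s\}}\|_{(0)}^{1/2}\,ds .
\]
The choice $r_i=q_i=(d+2)/2$ gives the Lorentz norms of the Introduction.

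\begin{Le}\label{spaces}
There is $\theta_*>0$ such that the following holds for $|\theta|\le\theta_*$, with
$\kappa=1+2\theta/d$.
\begin{enumerate}
\item[(a)] $\iint|F||w|^{2\kappa}\le C\|F\|_{(\theta)}\|w\|_V^{2\kappa}$ for $w$ with
values in $H^1(\R^d)$, and
$\|\one_S\|_{(\theta)}\le C\|\one_S\|_{(0)}^{1-\theta}$ for every measurable set $S$.
\item[(b)] $\|F\|_{(0)}\le C[F]_1$ and $\|F^2\|_{(0)}^{1/2}\le C[F]_2$. On $Q$, if
$\theta>0$, then $[F]_1\le C\|F\|_{(\theta)}$ and
$[F]_2\le C\|F^2\|_{(\theta)}^{1/2}$.
\item[(c)] Let $\|\cdot\|^*_{\theta_0}$ be the norm of \cite{DM}, with
$0<\theta_0<1$. The two pairs and $\theta>0$ can be chosen so that
$\|F\|_{(\theta)}\le C\|F\|^*_{\theta_0}$ on $Q$. The same is true for
$\|\cdot\|_{r,q}$ if $r,q>1$ and $\frac d{2r}+\frac1q<1$.
\end{enumerate}
\end{Le}

The proof is in Section \ref{appspaces}.

\subsection{Hypotheses and definitions}

The filtration $(\cF_t)$ satisfies the usual conditions and carries independent
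Brownian motions $B^i$. All coefficients are predictable, and $h$ takes values in
$\ell^2$. We write $f^0=f(\cdot,0,0)$, and similarly $g^0$ and $h^0$.

\medskip\noindent{\bf Assumption (H).} We have $|a|\le K$ and
$az\cdot z\ge\lambda|z|^2$. The functions $f,g,h$ of $(y,z)\in\R\times\R^d$ are
$K$-Lipschitz in $y$. They are Lipschitz in $z$ with constants $K,\alpha,\beta$
respectively, and $\nu:=\lambda-\alpha-\beta^2/2>0$.
\medskip

The \emph{structure constants} are $d,K,\lambda,\alpha,\beta$ and the two critical
pairs. We assume that $|f^0|+|g^0|^2+|h^0|^2$ is a.s.\ integrable on
$(0,T)\times\cO'$ for every $\cO'\Subset\cO$.

A \emph{local solution} is an adapted process with paths in
$C([0,T];L^2_{loc}(\cO))\cap L^2(0,T;H^1_{loc}(\cO))$ which satisfies \eqref{e0}
against test functions in $C_c^\infty(\cO)$. We say that $u\le M$ on $\partial\cO$ if
$(u-M)^+\in V(\cO)$ a.s. These notions include those of \cite{DM}.

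\subsection{Reduction to a linear equation}

For a function $\Xi(y,z)$ we have, with $0/0=0$,
\[
\Xi(u,\nabla u)=\Xi(0,0)+\frac{\Xi(u,0)-\Xi(0,0)}u\,u
+\frac{(\Xi(u,\nabla u)-\Xi(u,0))\otimes\nabla u}{|\nabla u|^2}\,\nabla u .
\]
Apply this to $f,g,h$. It shows that a local solution of \eqref{e0} solves
\begin{equation}\label{lin}
du=\big(\dv[A\nabla u+b_1u+g]+b_2\cdot\nabla u+b_3u+f\big)dt
+(\sigma\nabla u+b_4u+h)\cdot dB,
\end{equation}
where the free terms $(f,g,h)$ now stand for $(f^0,g^0,h^0)$. The coefficients are
predictable and bounded by structure constants, and
$Az\cdot z-\frac12|\sigma z|^2\ge\nu|z|^2$. In the same way $u-M$ solves an equation
\eqref{lin} with free terms $(f^M,g^M,h^M)$.

We prove both theorems for \eqref{lin}, with $M=0$. In particular they also cover
coefficients $A$ and $\sigma$ that depend measurably on $(u,\nabla u)$.

\subsection{Subsolutions}

Call $\Phi$ \emph{admissible} if $\Phi\in C^1(\R)$ vanishes on $(-\infty,0]$ and
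$\Phi''$ is nonnegative, bounded and piecewise continuous. We take $\Phi''$
left-continuous, so that $\Phi''(0)=0$. Below, $K'$ is a fixed large structure
constant and $\tau\le T$ is a stopping time.

\begin{Def}
Let $U\subset\R^d$ be open. Let $v\ge0$ be predictable, with paths in
$L^\infty_tL^2_{loc}(U)\cap L^2_tH^1_{loc}(U)$. Let $\Gamma,\varphi\ge0$ be
predictable, with $\Gamma^2+\varphi(1+v)$ a.s.\ integrable on $(0,\tau)\times U'$
for $U'\Subset U$. We call $v$ a \emph{subsolution} in $U$ on $[0,\tau]$ with
\emph{data} $(\Gamma,\varphi)$ if there is a predictable $H$, with
$|H|\le K'(|\nabla v|+\Gamma)$ on $\{v>0\}$, such that for $t\le\tau$
\begin{multline}\label{ito}
\int\eta^2\Phi(v)\,dx\Big|_0^t+\frac\nu2\int_0^t\!\!\int\eta^2\Phi''(v)|\nabla v|^2
\le\int_0^t\!\!\int\partial_t(\eta^2)\Phi(v)+\int_0^t(\eta^2\Phi'(v),H)\,dB\\
+K'\int_0^t\!\!\int\Big[\eta(\eta+|\nabla\eta|)\Phi'(v)(|\nabla v|+\Gamma)
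+\eta^2\big(\Phi''(v)\Gamma^2+\Phi'(v)\varphi\big)\Big].
\end{multline}
This is required for all admissible $\Phi$ and all deterministic Lipschitz
$\eta(t,x)\ge0$ supported in a compact subset of $U$.
\end{Def}

If $v$ is a subsolution, so is $(v-k)^+$ for a constant $k\ge0$, with the same data.

\begin{Le}\label{sub}
Let $u$ be a local solution of \eqref{lin} with $N_0(|g|+|h|,f^+)<\infty$ a.s. Let $k$
be $\cF_0$-measurable. Then $v=(u-k)^+$ is a subsolution in $\cO$ with data
\[
\Gamma=\one_{\{v>0\}}(|g|+|h|+|u|),\qquad\varphi=\one_{\{v>0\}}(f^++|u|).
\]
If a.s.\ $v\le\psi$ for some $\psi\in V(\cO)$, then the extension of $v$ by zero is
a subsolution in $\R^d$.
\end{Le}

\begin{proof}
Write \eqref{lin} as $du=(\dv G+F)dt+H\cdot dB$. On $\{v>0\}$ we have
\[
G\cdot\nabla u-\tfrac12|H|^2\ge\tfrac\nu2|\nabla u|^2-C\Gamma^2,\quad
|G|+|H|\le C(|\nabla u|+\Gamma),\quad F\le C(|\nabla u|+\varphi).
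\]
Suppose first that $\Phi''$ is continuous with compact support. Mollify the equation
in $x$, apply It\^o's formula and pass to the limit. This shows that
$d\int\eta^2\Phi(v)$ has martingale part $(\eta^2\Phi'(v),H)\,dB$ and drift
\[
\int\partial_t(\eta^2)\Phi-\eta^2\Phi''\big(G\cdot\nabla u-\tfrac12|H|^2\big)
-2\eta\Phi'G\cdot\nabla\eta+\eta^2\Phi'F .
\]
Hence \eqref{ito} holds. For general $\Phi$, approximate $\Phi''$ boundedly and
pointwise. Dominated convergence applies, since $\eta^2\varphi v$ is integrable by
Lemma \ref{spaces}(a).

Now let $v\le\psi$, and take the cutoffs $\eta_n$ of Lemma \ref{trunc}. Use
\eqref{ito} with $\Phi(y)=(y^+)^2$ and $\eta=\eta_n$. By Young's inequality,
\[
\frac\nu2\int_0^t\|\eta_n\nabla v\|^2\le\|v_0\|^2
+C\int_0^t\!\!\int\big(v^2(1+|\nabla\eta_n|^2)+\Gamma^2+\varphi v\big)
+\text{local martingale}.
\]
The increasing part on the right is a.s.\ bounded uniformly in $n$, because
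$\|v\nabla\eta_n\|\le4\|\nabla\psi\|$. Lemma \ref{leng} and Fatou's lemma give
$\nabla v\in L^2(Q)$ a.s. Hence $\eta_nv\to v$ in $L^2(0,T;H^1_0(\cO))$.

Finally, let $\eta$ be a cutoff on $\R^d$ and use $\eta\eta_n$ in \eqref{ito}. The
terms containing $\nabla\eta_n$ are at most
$C\iint\psi|\nabla\eta_n|(|\nabla v|+\Gamma)$, which tends to $0$. The other terms,
and the quadratic variation of the error in the stochastic integral, are handled by
dominated convergence.
\end{proof}

We use the following three facts without further comment.

\emph{Scaling.} If $R\le1$, then $v(R^2t,Rx)$ is a subsolution with data
$(R\Gamma,R^2\varphi)(R^2t,Rx)$. For $\theta\ge0$ this does not increase $N_\theta$.

\emph{Restarting.} No constant depends on the stochastic basis. Every estimate can
therefore be started at a stopping time $\sigma$, and it holds conditionally on
$\cF_\sigma$. Indeed, one uses $(\cF_{\sigma+t})$ and $P(\cdot\mid S)$ for
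$S\in\cF_\sigma$.

\emph{Stopping.} The norms above, taken over $(0,t)$, are adapted, increasing and
left-continuous in $t$. They are thus at most $n$ at the first time they exceed $n$.

\section{Estimates of the uniform norm}\label{unif}

We write $|X|_p=(E|X|^p)^{1/p}$. Norms in time are taken over $(0,\tau)$.

\subsection{The energy estimate}

\begin{Le}\label{energy}
Let $v$ be a subsolution with data $(\Gamma+v,\varphi+v)$, and let $\eta$ be a cutoff
with $\eta_0v_0=0$. For a suitable structure constant $C_0$, put
\[
D_m=\iint\big(\partial_t(\eta^2)+C_0m^2(\eta^2+|\nabla\eta|^2)\big)^+v^m
+C_0m^2\iint\eta^2(\Gamma^2v^{m-2}+\varphi v^{m-1}).
\]
Then for $p>0$, $m\ge2\vee2p$ and any random variable $N\ge0$,
\[
\big|\,\|\eta v^{m/2}\|_V^{2/m}\vee N\big|_p\le(C_pm)^{1/m}
\big|D_m^{1/m}\vee N\big|_p .
\]
\end{Le}

\begin{proof}
Let $\Phi$ be admissible with $\Phi''(y)=m(m-1)(y\wedge n)^{m-2}$ for $y>0$. Since
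$\Phi''$ is nondecreasing, $\Phi'^2\le2\Phi\Phi''$. One also checks that
$y\Phi'\le y^2\Phi''\le m^2\Phi$. Therefore
\[
|\nabla(\eta\sqrt{\Phi(v)})|^2\le2|\nabla\eta|^2\Phi(v)+\eta^2\Phi''(v)|\nabla v|^2 .
\]
Young's inequality in \eqref{ito} now gives
\begin{equation}\label{dom}
\|\eta\sqrt{\Phi(v_t)}\|^2+\int_0^t\|\nabla(\eta\sqrt{\Phi(v)})\|^2
\le CD(t)+\text{local martingale}.
\end{equation}
Here $D(t)$ is the integral defining $D_m$, taken up to time $t$, with
$\Phi,\Phi''/m^2,\Phi'/m$ in place of $v^m,v^{m-2},v^{m-1}$. In particular
$D(\tau)\le D_m$. Apply Lemma \ref{leng} with $s=p/m\le1/2$ and the variable $N^m$.
Note that $(1-s)^{-1/p}\le4^{1/m}$. Then let $n\to\infty$.
\end{proof}

\subsection{Local estimate}

\begin{Pro}\label{local}
Let $\theta\in(0,\theta_*]$, $p>0$ and $t_0\ge0$. Let $v$ be a subsolution in $B_1$
with data $(\Gamma+v,\varphi+v)$. If $t_0=0$, assume that $v_0=0$. Then
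\[
\Big|\sup_{(t_0,\tau)\times B_{1/2}}v\Big|_p\le
C\big|\,\|v\|_{2,2}+N_\theta(\Gamma,\varphi)\big|_p ,
\]
where the norms on the right are taken on $(0,\tau)\times B_1$. The constant depends
only on $p,\theta,t_0,T$ and the structure constants.
\end{Pro}

\begin{proof}
Let $N=N_\theta(\Gamma,\varphi)$. Adding a small constant if necessary, we assume
$N>0$. For $\frac12\le a\le1$ put $Q_a=(2(1-a)t_0,\tau)\times B_a$. Define
\[
\bar v=v\vee N,\quad d\mu=\Big(1+\frac{\Gamma^2}{N^2}+\frac\varphi N\Big)dx\,dt,\quad
I_m(a)=N\vee\Big(\int_{Q_a}\bar v^m d\mu\Big)^{1/m},\quad S(a)=\sup_{Q_a}\bar v .
\]
The density of $\mu$ on $Q_1$ is bounded by $C$ in the norm $\|\cdot\|_{(\theta)}$.
In particular $\mu(Q_1)\le C$.

For $a<a'$ take a standard cutoff $\eta$ between $Q_a$ and $Q_{a'}$. With
$\kappa=1+2\theta/d$, Lemma \ref{spaces}(a) and the definition of $D_m$ give
\[
I_{\kappa m}(a)\le C^{1/m}\big(\|\eta v^{m/2}\|_V^{2/m}\vee N\big),\qquad
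D_m\le Cm^2(a'-a)^{-2}I_m(a')^m .
\]
By Lemma \ref{energy}, it follows that
$|I_{\kappa m}(a)|_p\le(Cm^3(a'-a)^{-2})^{1/m}|I_m(a')|_p$. Iterate this along
$m=\kappa^jm_0$, where $m_0=2\vee2p$, with geometrically decreasing gaps between the
radii. We obtain
\begin{equation}\label{moser}
|S(a)|_p\le C(a'-a)^{-C}|I_{m_0}(a')|_p .
\end{equation}

We next check finiteness. We have $I_2(7/8)\le C(N+\|\eta v\|_V)$ for a suitable
cutoff. Stop when this bound exceeds a large level, and use \eqref{moser} with
$p=1$. This shows that $S(3/4)<\infty$ a.s. By stopping again and monotone
convergence, we may assume that $S(3/4)$ is bounded.

For small $e>0$, H\"older's inequality gives
$\int_{Q_1}\bar v^e d\mu\le C\|\bar v\|_{2,2}^e$. Hence
\[
I_{m_0}(a')\le CS(a')^{1-e/m_0}(\|v\|_{2,2}+N)^{e/m_0}.
\]
Insert this in \eqref{moser} and use the inequalities of H\"older and Young. For
$\frac12\le a<a'\le\frac34$ we get
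\[
|S(a)|_p\le\tfrac12|S(a')|_p+C(a'-a)^{-C}\big|\,\|v\|_{2,2}+N\big|_p .
\]
The usual iteration over radii absorbs the first term.
\end{proof}

\subsection{A scale-invariant estimate}

Put $\rho_0=2\|\one_Q\|_{(0)}^{1/2}$.

\begin{Pro}\label{atom}
Let $0<\rho\le\rho_0$, and let $S\subset Q$ be a predictable random set with
$\|\one_S\|_{(0)}\le\rho^2$. Let $v$ be a subsolution in $\R^d$ which vanishes outside
$\cO$, with $v_0=0$ and data $(\rho^{-1}\one_S+v,\rho^{-2}\one_S+v)$. Then
$E\|v\|_\infty^p\le C_p$ for all $p>0$, with $C_p$ independent of $\rho$ and $S$.
\end{Pro}

\begin{proof}
By Proposition \ref{local} and stopping, $v$ is a.s.\ bounded. Stopping again, we may
assume that it is bounded by a constant. Put
\[
\Theta=\rho^{-2}\one_S,\qquad e=2\theta_*/d,\qquad
Z_m=(\rho^{-d}\|v^{m/2}\|_V^2)^{1/m}.
\]
Lemma \ref{spaces}(a) gives
$\|\Theta\|_{(\theta)}\le C\rho^{-2\theta}=C\rho^{-d(\kappa-1)}$. For $\theta\ge0$
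the same bound holds for $\one_Q$, because $\rho\le\rho_0$. Taking $\kappa=l/m$, we
get
\begin{equation}\label{tr}
\rho^{-d}\iint\Theta v^l\le CZ_m^l\quad\text{if }|l-m|\le em,\qquad
\rho^{-d}\iint v^l\le CZ_m^l\quad\text{if }0\le l-m\le em .
\end{equation}

Fix $m_0\ge2\vee2p\vee(2/e)$. Use Lemma \ref{energy} with $m=m_0$ and
$\eta=e^{-C_0m_0^2t}$ on $\cO$. The first term of $D_{m_0}$ vanishes. By \eqref{tr},
$|Z_{m_0}|_p\le C(1+|Z_{m_0}|_p^{1-1/m_0})$. The left side is finite since $v$ is
bounded, so $|Z_{m_0}|_p\le C$.

Next take $\eta=1$ on $\cO$, $m\ge m_0$ and $m'=(1+e)m$. The exponents $m'$, $m'-1$
and $m'-2$ lie in $[m,m']$. So \eqref{tr} gives
$\rho^{-d}D_{m'}\le Cm'^2(Z_m\vee1)^{m'}$. Lemma \ref{energy} with $N=\rho^{d/m'}$
yields
\[
|Z_{m'}\vee1|_p\le(Cm'^3)^{1/m'}|Z_m\vee1|_p .
\]
The product of these constants converges, and $\liminf_mZ_m\ge\|v\|_\infty$. Fatou's
lemma concludes the proof.
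\end{proof}

\section{Maximum principle for local solutions}\label{maxsec}

\subsection{The solution with null Dirichlet condition}

\begin{Pro}\label{dir}
Assume that $\mathcal N:=[f]_1+[g]_2+[h]_2<\infty$ a.s. Then \eqref{lin} has a
solution $v\in V(\cO)$ with $v_0=0$, and $E\|v\|_\infty^p\le C_pE\mathcal N^p$ for all
$p>0$. Moreover, $v$ is a.s.\ a uniform limit of solutions with bounded free terms.
\end{Pro}

\begin{proof}
We cut the free terms into predictable pieces, by height and then by time. For
$j,l\in\mathbb Z$ let
\[
S_j=\{2^j<|f|\le2^{j+1}\},\qquad
\tau_{j,l}=T\wedge\inf\{t:\|\one_{S_j}\one_{(0,t)}\|_{(0)}>4^l\}.
\]
The sets $S_{j,l}=S_j\cap\{\tau_{j,l-1}<t\le\tau_{j,l}\}$ partition $\{f\ne0\}$ up
to a null set, and $\|\one_{S_{j,l}}\|_{(0)}\le4^l$. They are empty unless
$2^l\le\rho_0$.

Let $v_{j,l}\in V(\cO)$ solve \eqref{lin} with zero initial value and free terms
$(f\one_{S_{j,l}},0,0)$. It exists and is unique by the variational theory for
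coercive linear equations \cite{KR}. It vanishes up to time $\tau_{j,l-1}$. Put
\[
w_{j,l}=2^{j+1}4^l\,\one_{\{\tau_{j,l-1}<T\}}.
\]
Apply Lemma \ref{sub} and Proposition \ref{atom}, with $\rho=2^l$, to
$v_{j,l}^\pm/(2^{j+1}4^l)$, restarting at $\tau_{j,l-1}$. This gives
\[
\|v_{j,l}\|_\infty=w_{j,l}Z_{j,l},\qquad
E\big(Z_{j,l}^q\mid\cF_{\tau_{j,l-1}}\big)\le C_q\quad\text{for all }q>0 .
\]
If $\tau_{j,l-1}<T$, then $4^{l-1}<\|\one_{S_j}\|_{(0)}$. Hence
\[
\sum_{j,l}w_{j,l}\le C\sum_j2^j\|\one_{S_j}\|_{(0)}\le C[f]_1 .
\]

We treat $g$ and $h$ in the same way, with the weights
$2^{j+1}2^l\one_{\{\tau_{j,l-1}<T\}}$. These sum to at most $C[g]_2$ and $C[h]_2$
respectively. Enumerate all the pieces as $v_1,v_2,\dots$ and put
$\Sigma=\sum_i\|v_i\|_\infty$. Lemma \ref{sum} gives
$E\Sigma^p\le C_pE\mathcal N^p$. Stopping the free terms when $\mathcal N$ becomes
large shows that $\Sigma<\infty$ a.s.

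It remains to check that $v=\sum v_i$ is a solution. Let $w=\sum_{n<i\le n'}v_i$,
with free terms $f',g',h'$. Apply \eqref{dom} to $w^\pm$, with $m=2$ and
$\eta=e^{-4C_0t}$ on $\cO$. Then
\[
D(T)\le C\iint\big(|g'|^2+|h'|^2+\Sigma|f'|\big).
\]
This tends to $0$ a.s.\ as $n\to\infty$, uniformly in $n'$, by dominated convergence.
By Lemma \ref{leng} the series converges in probability in the norm $\|\cdot\|_V$.
We can therefore pass to the limit in the equation.
\end{proof}

\subsection{Proof of Theorem \ref{max}}

Let $u$ solve \eqref{lin} with $u^+\in V(\cO)$. We may assume that the right side of
the estimate is finite. Let $v$ be given by Proposition \ref{dir} for the free terms
$(f^+,g,h)$. Then $w=u-v$ is a local solution with free terms $(-f^-,0,0)$ and
initial value $\xi$. It satisfies $w^+\le u^++|v|\in V(\cO)$.

Put $k=\|\xi^+\|_\infty+\eps$. By Lemma \ref{sub}, $z=(w/k-1)^+$ is a subsolution in
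$\R^d$ with $z_0=0$ and data $(\one_Q+z,\one_Q+z)$. Apply Proposition \ref{atom}
with $S=Q$ and $\rho=\rho_0$ to a constant multiple of $z$. This gives
$E(\|z\|_\infty^p\mid\cF_0)\le C$. Letting $\eps\to0$, we obtain
$E\|w^+\|_\infty^p\le CE\|\xi^+\|_\infty^p$. Since $u^+\le w^++|v|$, the theorem
follows.\qed

\section{H\"older continuity}\label{holsec}

\subsection{A growth lemma}\label{growthsec}

\begin{Le}\label{growth}
Given $\theta\in(0,\theta_*]$ and $c_1,\delta\in(0,1)$, there is $\eps\in(0,1/4)$
with the following property. Let $v\le1$ be a subsolution in $B_2$ on $[0,\tau]$,
where $\tau\le1$. Assume that $N_\theta(\Gamma,\varphi)\le\eps^2$ and
$|\{v_0=0\}\cap B_1|\ge c_1|B_1|$. Then
\[
P\Big(\sup_{(2^{-8},\tau)\times B_{1/2}}v>1-\eps\Big)\le\delta .
\]
\end{Le}

\begin{proof}
Let $\Psi$ be an admissible function with
\[
\Psi(y)=-\log\Big(1-\frac y{1+\eps}\Big)-\frac y{1+\eps}\quad\text{for }0\le y\le1 .
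\]
On $(0,1]$ we have $\Psi'^2\le\Psi''\le\eps^{-2}$. The number $L=\Psi(1)$ tends to
infinity as $\eps\to0$. Constants in this proof do not depend on $\eps$.

Choose a cutoff $0\le\eta(x)\le1$ in $B_2$, equal to $1$ on $B_1$, with
$|\operatorname{supp}\eta\setminus B_1|\le c_1|B_1|/4$. Put
$\mathcal E_t=\int_0^t\!\int\eta^2\Psi''(v)|\nabla v|^2$. The bound on the data gives
$\iint(\Psi''(v)\Gamma^2+\Psi'(v)\varphi)\le C$. By \eqref{ito} and Young's
inequality,
\[
\int_{B_1}\Psi(v_t)+\frac\nu4\mathcal E_t\le\Big(1-\frac{3c_1}4\Big)|B_1|L+C
+\mathcal M_t ,
\]
where $\mathcal M$ is a local martingale with
$\langle\mathcal M\rangle_t\le C(\mathcal E_t+1)$. Hence $E\mathcal E_\tau\le CL$ and
$E\sup\mathcal M^2\le CL$. For large $L$, outside an event of probability $C/L$, we
therefore have
\[
\int_{B_1}\Psi(v_t)\le(1-c_1/2)|B_1|L\quad\text{for all }t\le\tau .
\]

When this holds, the function $z_t=(\Psi(v_t)-(1-c_1/4)L)^+$ vanishes on a subset of
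$B_1$ of measure at least $c_1|B_1|/4$. Poincar\'e's inequality then gives
$\int_0^\tau\!\int_{B_1}z^2\le C\mathcal E_\tau$. On $\{v>1-2\eps\}$ we have
$\Psi(v)\ge L-\log3$, and so $z\ge c_1L/8$ for large $L$. Including the exceptional
event, we conclude that
\[
E\big|\{v>1-2\eps\}\cap((0,\tau)\times B_1)\big|\le C/L .
\]
Apply Proposition \ref{local} with $p=2$ to $w=(v-1+2\eps)^+$, which is at most
$2\eps$. We get
\[
E\sup_{(2^{-8},\tau)\times B_{1/2}}w^2\le C(\eps^2/L+\eps^4).
\]
The probability in the statement is thus at most $C(1/L+\eps^2)$. This is less than
$\delta$ for small $\eps$.
\end{proof}

\subsection{From one scale to the next}\label{onestep}

Let $u$ solve \eqref{lin} on $[0,\tau]$. Balls are centred at a fixed point. We are
in one of two cases:
\begin{itemize}
\item $B_1\subset\cO$; or
\item $u\in V(\cO)$ is extended by zero, and $\cO$ satisfies the condition of
Theorem \ref{holder}(ii).
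\end{itemize}
Put $\Gamma=|g|+|h|+|u|$ and $\varphi=|f|+|u|$. By Lemma \ref{sub}, for $R\le1$,
\begin{equation}\label{adm}
(\pm u-k)^+\text{ is a subsolution in $B_R$ with data $(\Gamma,\varphi)$ if }
B_R\subset\cO\text{ or }k\ge0 .
\end{equation}
In this subsection we assume that
\begin{equation}\label{norm}
|u|\le\tfrac12\quad\text{and}\quad N_\theta(\Gamma,\varphi)\le1
\quad\text{on }[0,\tau]\times B_1 .
\end{equation}
Let $\theta_1=\theta/(2\max q_i)$. By H\"older's inequality in time, for $r\le1$,
\begin{equation}\label{short}
N_{\theta/2}(\Gamma,\varphi)\le Cr^{\theta_1}\quad\text{on }[s,s+r^2]\times B_1 .
\end{equation}
Here and below, all times are restricted to $[0,\tau]$. Given an exponent $\gamma$,
we say that $u$ is \emph{$(r,\Lambda)$-regular at time $s$} if, on $\{s\le\tau\}$,
\[
\osc_{B_R}u_s\le(\Lambda R)^\gamma\quad\text{for all }r\le R\le1 .
\]

\begin{Le}\label{step}
Let $m=4(d+3)$. There are $\rho\in(0,\frac12]$ and $\gamma_0\in(0,1]$ such that, for
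each $\gamma\in(0,\gamma_0]$, there is $r_0\in(0,1)$ with the following property.

Let $r\le r_0$ and $r^2/2\le s'-s\le r^2$. Suppose that $u$ is $(r,\Lambda)$-regular
at time $s$, where $\Lambda\ge1$ is $\cF_s$-measurable. Then there is an
$\cF_{s'}$-measurable $Z\ge1$ with $E(Z^m\mid\cF_s)\le1/\rho$ such that
\[
\osc_{[s,s']\times B_r}u\le(Z\Lambda r)^\gamma\quad\text{and}\quad
u\text{ is $(\rho r,Z\Lambda)$-regular at time }s' .
\]
\end{Le}

\begin{proof}
We work conditionally on $\cF_s$, on the event $\{s<\tau\}$. Elsewhere $Z=1$ will do.
No constant $C$ in this proof depends on $\rho$ or $\gamma$.

\emph{Step 1: an envelope at time $s$.} For $j\ge0$ put
\[
R_j=2^jr,\qquad\ell_j=(\Lambda R_j)^\gamma,\qquad e_j=\ell_{j+1}-\ell_j .
\]
Then $\frac\gamma2r^\gamma\le e_j\le e_{j+1}\le2e_j$. If $R_j\le1$, let $S_j$ and
$I_j$ be the supremum and infimum of $u_s$ on $B_{R_j}$. Otherwise put
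$S_j=\frac12$ and $I_j=-\frac12$. In all cases $S_i-I_{i'}\le\ell_{i\vee i'}$. Define
the $\cF_s$-measurable levels
\[
\ok_j=\max_{i\ge j}(S_i-\ell_i+\ell_j),\qquad
\uk_j=\min_{i\ge j}(I_i+\ell_i-\ell_j).
\]
They satisfy
\[
\uk_j\le I_j\le S_j\le\ok_j,\qquad\ok_j-\uk_j\le\ell_j,\qquad
\ok_{j+1}\le\ok_j+e_j,\qquad\uk_{j+1}\ge\uk_j-e_j .
\]
If $R_j\le1$ and $B_{R_j}\not\subset\cO$, then $u_s=0$ on a subset of $B_{R_j}$ of
positive measure, so $\uk_j\le0\le\ok_j$. By \eqref{adm}, $(u-\ok_j)^+$ and
$(\uk_j-u)^+$ are therefore subsolutions in $B_{R_j}$ whenever $R_j\le1$. Both vanish
at time $s$.

\emph{Step 2: the envelope persists at large radii.} Call $j\ge1$ \emph{good} if
\[
\uk_j-e_j\le u\le\ok_j+e_j\quad\text{on }[s,s']\times(B_{R_{j-1}}\cap B_1).
\]
By \eqref{norm}, $j$ is good when $R_j>1$. Let $J$ be the largest index that is not
good, with $J=1$ if there is none.

Fix $j\ge2$ with $R_j\le1$. Stop at the first time when $u$ leaves
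$[\uk_{j+1}-e_{j+1},\ok_{j+1}+e_{j+1}]$ on a subset of $B_{R_j}$ of positive measure.
On $\{J=j\}$ this does not happen before $s'\wedge\tau$. Up to this time, the two
subsolutions of Step 1 are at most $e_j+e_{j+1}\le3e_j$.

Rescale $B_{R_j}$ to $B_1$. The time interval then has length at most $4^{-j}$, so
the $L^2$ norms of the subsolutions are at most $C2^{-j}e_j$. Require
$\gamma_0\le\theta_1/4$, and take $r_0$ small depending on $\gamma$. Then
\eqref{short} shows that their data satisfy
\[
N_{\theta/2}\le Cr^{\theta_1}\le r^{\theta_1/2}e_j\le2^{-j\theta_1/2}e_j .
\]
On $\{J=j\}$, one of the subsolutions exceeds $e_j$ in $B_{R_{j-1}}$. Apply
Proposition \ref{local} with $t_0=0$ and $p=2(2m+1)/\theta_1$. Markov's inequality
gives
\begin{equation}\label{tail}
P(J=j)\le C2^{-(2m+1)j}.
\end{equation}

For $R\in[r,1]$, take the least $j>J$ with $R_{j-1}\ge R$. This $j$ is good, and
$R_j\le2^{J+1}R$. Hence
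\begin{equation}\label{far}
\osc_{[s,s']\times B_R}u\le\ell_j+2e_j\le\ell_{j+2}\le(2^{J+3}\Lambda R)^\gamma .
\end{equation}

\emph{Step 3: a gain at the smallest radius.} Let $\rho\in(0,\frac12]$ be arbitrary
for the moment. By \eqref{tail}, there is $j_*\ge5$ depending only on $\rho$ with
$P(J\ge j_*)\le\rho^{2m}$. We require $r_0\le2^{-j_*}$.

Put $\ell=\ell_{j_*+2}$ and $k=\uk_{j_*}-e_{j_*}+\ell/2$. Stop at the first time when
$|u-k|>\ell/2$ on a subset of $B_{16r}$ of positive measure. On $\{J<j_*\}$ this does
not happen before $s'\wedge\tau$. Consider
\[
v=\frac2\ell\big(\pm(u-k)\big)^+ ,
\]
which is at most $1$ up to this time. We choose the sign in an $\cF_s$-measurable
way, together with a radius $\varrho$.
\begin{itemize}
\item If $B_{4r}\subset\cO$, let $\varrho=2r$. Choose the sign so that $v_s=0$ on at
least half of $B_\varrho$.
\item Otherwise let $\varrho=8r$, and choose the sign so that $\pm k\ge0$. Then
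$v_s=0$ on $B_\varrho\setminus\cO$, which has measure at least
$2^{-d}c_0|B_\varrho|$.
\end{itemize}
In both cases $v$ is a subsolution in $B_{2\varrho}$, by \eqref{adm}.

Let $\eps$ be given by Lemma \ref{growth} for $\theta/2$, $\delta=\rho^{2m}$ and
$c_1=\min(\frac12,2^{-d}c_0)$. It does not depend on $\gamma$. Since
$\ell\ge r^\gamma$, the data of $v$ satisfy
$N_{\theta/2}\le Cr^{\theta_1-\gamma}\le\eps^2$ if $r_0$ is small. Also
$2^{-8}\varrho^2<s'-s\le\varrho^2$ and $r\le\varrho/2$.

We apply Lemma \ref{growth} after rescaling $B_\varrho$ to $B_1$. Outside an event
$\mathcal B\in\cF_{s'}$ of probability at most $2\rho^{2m}$, either $s'>\tau$ or
$v_{s'}\le1-\eps$ on $B_r$. Here we used the continuity of $u$ in $L^2_{loc}$. In the
second case,
\begin{equation}\label{gain}
\osc_{B_r}u_{s'}\le(1-\eps/2)(2^{j_*+2}\Lambda r)^\gamma\le(\Lambda\rho r)^\gamma ,
\end{equation}
provided that $\gamma_0$ is so small that
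$(1-\eps/2)(2^{j_*+2}/\rho)^{\gamma_0}\le1$.

\emph{Step 4: conclusion.} Put $Z=2^{J+3}(1+\rho^{-1}\one_{\mathcal B})$. The bound on
the cylinder, and regularity for $R\ge r$, follow from \eqref{far}. For
$\rho r\le R\le r$, use \eqref{gain} outside $\mathcal B$, and \eqref{far} with
radius $r$ on $\mathcal B$. By \eqref{tail} and the Cauchy--Schwarz inequality,
\[
EZ^m\le\big(E2^{2m(J+3)}\big)^{1/2}\big(1+(2/\rho)^{2m}\,2\rho^{2m}\big)^{1/2}
\le C_* ,
\]
where $C_*$ does not depend on $\rho$ or $\gamma$. We now fix the parameters in
order: first $\rho=\min(\frac12,1/C_*)$, then $j_*$ and $\eps$, then $\gamma_0$, and
finally $r_0$.
\end{proof}

\subsection{The modulus of continuity}

\begin{Pro}\label{modulus}
Suppose that $B_2\subset\cO$, or that the second case of Section \ref{onestep}
holds. We do not assume \eqref{norm}. Put
\[
Y_t=2\|\xi\|_{C^{\delta_0}(B_2)}+2\sup_{(0,t)\times B_2}|u|
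+N_\theta\big(\Gamma\one_{(0,t)\times B_2},\varphi\one_{(0,t)\times B_2}\big),
\]
and let $c=\min(\gamma_0,\delta_0)/8$ and $\gamma_p=c/(1+p)$. Then
$E\|u\|^p_{C^{\gamma_p}([0,T]\times B_1)}\le CEY_T^p$. If $Y_T<\infty$ a.s., this
H\"older norm is a.s.\ finite.
\end{Pro}

\begin{proof}
Let $\gamma=8\gamma_p$ and $2r\le r_0$. Let $\omega_r$ be the supremum of the
oscillations of $u$ over the cylinders $[t,t+r^2]\times B_r(x)$ with $x\in B_1$.
Constants may now depend on $\gamma$ and $T$.

\emph{Step 1.} Suppose that \eqref{norm} holds on $[0,\tau]\times B_2$, and that
\begin{equation}\label{init}
\osc_{B_R(x)}u_0\le2(R\vee\sqrt r)^\gamma\quad\text{for }x\in B_1,\ R\le1 .
\end{equation}
We claim that, with times restricted to $[0,\tau]$,
\begin{equation}\label{prob}
P(\omega_r>r^{\gamma/4})\le Cr .
\end{equation}

Fix $x\in B_1$ and $t^*\ge4r^2$. Put
\[
\varrho_1=r_0\wedge\sqrt{t^*},\qquad\varrho_n=\rho^{n-1}\varrho_1,\qquad
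s_n=t^*-\varrho_n^2 .
\]
Then $u$ is $(\varrho_1,\Lambda_1)$-regular at time $s_1$, for the following choice
of $\Lambda_1$. If $\varrho_1=r_0$, take $\Lambda_1=1/r_0$ and use \eqref{norm}.
Otherwise $s_1=0$; take $\Lambda_1=2^{1/\gamma}(1\vee\sqrt r/\varrho_1)$ and use
\eqref{init}.

Choose $n$ with $\varrho_{n+1}<2r\le\varrho_n$. Apply Lemma \ref{step} successively
on $[s_1,s_2],\dots,[s_{n-1},s_n]$ and $[s_n,t^*]$. This gives
\[
E\Big(\osc_{[t^*-4r^2,t^*]\times B_{2r}(x)}u\Big)^{m/\gamma}
\le\rho^{-n}(\Lambda_1\varrho_n)^m
\le C(\Lambda_1\varrho_1)^m(r/\varrho_1)^{m-1}\le Cr^{m/2}.
\]
This oscillation therefore exceeds $r^{\gamma/4}$ with probability at most
$Cr^{m/4}=Cr^{d+3}$. There is a family of $Cr^{-d-2}$ such cylinders such that each
cylinder in the definition of $\omega_r$ lies in one of them. This proves
\eqref{prob}.

\emph{Step 2.} For $y>0$ let $\sigma$ and $\tau$ be the first times when $Y$ exceeds
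$yr^{\gamma/2}$ and $y$ respectively, both capped at $T$. If $\sigma>0$, then
$|u|\le\frac12yr^{\gamma/2}$ on $[0,\sigma]\times B_2$.

Work on the event $\{\sigma<T,\ Y_0\le y\}\in\cF_\sigma$. There, the process
$u_{\sigma+\cdot}/y$ satisfies \eqref{norm} up to time $\tau-\sigma$. It also
satisfies \eqref{init}: by the bound just given if $\sigma>0$, and by the H\"older
continuity of $\xi$ if $\sigma=0$. Apply \eqref{prob} conditionally on $\cF_\sigma$,
and split at time $\sigma$ the cylinders which contain it. We obtain
\begin{equation}\label{goodl}
P(\omega_r>2yr^{\gamma/4},\ Y_T\le y)\le Cr\,P(Y_T>yr^{\gamma/2}).
\end{equation}
Add $P(Y_T>y)$ to both sides and integrate against $py^{p-1}dy$. Since
$\gamma p\le1$,
\[
E\omega_r^p\le2^pr^{\gamma p/4}(1+Cr^{1-\gamma p/2})EY_T^p\le Cr^{\gamma p/4}EY_T^p .
\]
Summing over dyadic $r\le r_0/2$ gives
$E\sup_r(r^{-\gamma/8}\omega_r)^p\le CEY_T^p$. So $u$ has a H\"older continuous
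version with the stated bound. The last assertion follows from \eqref{goodl} and the
Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem \ref{holder}}

(i) Cover the projection of $Q'$ by finitely many small balls whose quadruples lie in
$\cO'$, and rescale each of them to $B_1$. Let $\chi(t)$ be smooth, equal to $0$ near
$t=0$ and to $1$ on $Q'$. Then $\chi u$ solves \eqref{lin} with zero initial value
and free terms $(\chi f+\chi'u,\chi g,\chi h)$.

Apply Proposition \ref{modulus} to $\chi u$. The supremum of $|u|$ on
$\operatorname{supp}\chi\times B_2$ is bounded by Proposition \ref{local}, applied to
$u^\pm$. By stopping, this supremum is a.s.\ finite whenever $N^0$ is. Taking $p=1$
then gives the almost sure statement.

For H\"older initial data, omit $\chi$. Use Proposition \ref{local} with $t_0=0$ for
$(\pm u-\|\xi\|_{L^\infty(\cO')})^+$.

(ii) Cover $\overline\cO$ by finitely many unit balls and use
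Proposition \ref{modulus}. The uniform norm is bounded by Theorem \ref{max}, applied
to $\pm u$, and by Lemma \ref{spaces}(b).

(iii) Let $v$ be given by Proposition \ref{dir}. It is a uniform limit of solutions
with bounded free terms, and these are continuous on $(0,T]\times\cO$ by (i). The
difference $u-v$ is a local solution with zero free terms, so it is also continuous
by (i).\qed

\section{Optimality}\label{opt}

\begin{Pro}\label{sharp1}
Let $s>1$ and $p>0$. For the equation $du=(\Delta u+f+\dv g)dt+h\,dB^1$, the estimate
of Theorem \ref{max} fails if $[f^+]_1$ is replaced by the norm of
$L^{(d+2)/2,s}(Q)$. It also fails if $[g]_2$ or $[h]_2$ is replaced by the norm of
$L^{d+2,s}(Q)$.
\end{Pro}

\begin{proof}
We start with $h$, and assume $0\in\cO$. Take an odd $\chi\in C_c^\infty(B_1)$ and a
point $x_*$ with $\chi(x_*)\ne0$. On $\R^d$ put
\[
W(t,\cdot)=\int_0^{t\wedge1}e^{(t-t')\Delta}\chi\,dB^1_{t'} .
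\]
This Gaussian field is continuous and odd in $x$, and $W(1,x_*)$ is nondegenerate.
Integration by parts in time shows that $W\to0$ as $|x|\to\infty$, uniformly in $t$.

Fix $n$ and a small $\rho$. Put $t_j=\sum_{i=1}^j\rho^{2i}$ and $x_1=0$. For
$1\le j\le n$ let
\[
h=\rho^{-j}\chi\big((x-x_j)/\rho^j\big)\quad\text{on }(t_{j-1},t_j],
\]
and let $h=0$ afterwards. The solution on $\R^d$ with zero initial value is
\[
U=\sum_{j=1}^nW_j\big((t-t_{j-1})^+/\rho^{2j},\,(x-x_j)/\rho^j\big),
\]
where the $W_j$ are independent copies of $W$. We choose $x_{j+1}=x_j\pm\rho^jx_*$,
with the sign of $W_j(1,x_*)$. Then $h$ is predictable.

As $\rho\to0$, $U(t_n,x_{n+1})$ converges in law to $\sum_j|W_j(1,x_*)|$. Also
$\sup_{(0,T)\times\partial\cO}|U|\to0$ in probability. By the deterministic maximum
principle, the Dirichlet solution $u$ differs from $U$ by at most this supremum.
Hence $\liminf_{\rho\to0}E\|u^+\|_\infty^p\ge c'n^p$. On the other hand
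$\|h\|_{L^{d+2,s}}\le Cn^{1/s}$. Letting $n\to\infty$ proves the claim.

For $f$ and $g$, use the pieces $\rho^{-2j}\chi$ and $\rho^{-j}(\chi,0,\dots,0)$,
rescaled in the same way. The field $W$ is then deterministic, and $W(1,\cdot)$ is
nonzero with mean zero. Choose $x_*$ with $W(1,x_*)>0$ and put
$x_{j+1}=x_j+\rho^jx_*$. The rest of the argument is unchanged.
\end{proof}

The statement in \cite{DM} formally allows $\theta=0$. Taking $s=(d+2)/2$ for $f$
shows that, for $d\ge3$, this value has to be excluded there. Theorem \ref{max} is
the substitute at that endpoint.

\begin{Pro}\label{sharp2}
On $[0,1]\times(-1,1)$, let $u$ solve
\[
du=u_{xx}\,dt+\sgn(x)u_x\,dB^1,\qquad u_0(x)=x,\qquad u(t,\pm1)=\pm1 .
\]
If $p\ge8$ and $E\|u\|^p_{C^\gamma([0,1]\times[-1/2,1/2])}<\infty$, then
$\gamma\le(2+2\log p)/(p-1)$.
\end{Pro}

Here $u-x$ solves a Dirichlet problem which satisfies {\bf (H)}, with bounded free
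terms and zero initial value.

\begin{proof}
Put $b=\sqrt{2\log p}$, so that $b\ge2$, and let $\phi(t)=b/\sqrt{1-t}$. Fix
$r\in(0,\frac12)$ and $t_*=1-r^2$. Let
\[
Z=\exp\Big(\int_0^{t_*}\phi\,dB^1-\frac12\int_0^{t_*}\phi^2dt\Big).
\]
Then $|Z|_{p/(p-1)}=r^{-b^2/(p-1)}$. By Girsanov's theorem, $\bar u=E(Zu)$ solves
\[
\bar u_t=\bar u_{xx}+\phi\sgn(x)\bar u_x\quad\text{for }t\le t_* ,
\]
with the same initial and boundary values as $u$. By uniqueness $\bar u$ is odd, so
$\bar u(t,0)=0$.

Let $\psi(y)=1-e^{-by/2}$. For $y\ge0$,
\[
\psi''+(b-y/2)\psi'=\tfrac b4(b-y)e^{-by/2}\ge-\psi/p .
\]
Indeed, the left side is nonnegative for $y\le b$. For $y>b$ it is at least
$-e^{-b^2/2}/(2e)=-1/(2ep)$, while $\psi\ge\frac12$.

It follows that $\frac2b(1-t)^{1/p}\psi(x/\sqrt{1-t})$ is a subsolution of the
equation of $\bar u$ on $(0,1)$. It lies below $\bar u$ on the parabolic boundary. By
comparison and H\"older's inequality,
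\[
\tfrac2b\psi(1)\,r^{2/p}\le\bar u(t_*,r)-\bar u(t_*,0)
\le r^{-b^2/(p-1)}\,|u(t_*,r)-u(t_*,0)|_p .
\]
Letting $r\to0$ gives $\gamma\le2/p+b^2/(p-1)$.
\end{proof}

\section{Appendix}

\subsection{Functional spaces: proof of Lemma \ref{spaces}}\label{appspaces}

(a) Let $(r,q)$ be critical. Define $\bar r,\bar q$ by
\[
\frac\kappa{\bar r}=1-\frac{1-\theta}r,\qquad\frac\kappa{\bar q}=1-\frac{1-\theta}q .
\]
For small $|\theta|$ they stay in a compact subset of $(1,\infty)$, and
$\frac d{2\bar r}+\frac1{\bar q}=\frac d2$. The Gagliardo--Nirenberg inequality
\[
\|w\|_{L^{2\bar r}}\le C\|w\|^{1-1/\bar q}\|\nabla w\|^{1/\bar q}
\]
gives $\|w^2\|_{\bar r,\bar q}\le C\|w\|_V^2$. H\"older's inequality then yields the
first claim.

For the second claim, note that $\one_S=F_1+F_2$ implies
$S\subset\bigcup_i\{|F_i|\ge\frac12\}$. For any set $S'$ we have
$\|\one_{S'}\|_{r/(1-\theta),q/(1-\theta)}=\|\one_{S'}\|_{r,q}^{1-\theta}$.

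(b) The first two bounds follow by summing over the sets $\{2^j<|F|\le2^{j+1}\}$. For
the others, the argument of (a) and Chebyshev's inequality give
\[
\|\one_{\{|F|>s\}}\|_{(0)}\le
C\min\big(1,(\|F\|_{(\theta)}/s)^{1/(1-\theta)}\big).
\]
Integrate this bound for $F$, and its square root for $F^2$ at the level $s^2$.

(c) The norm $\|\cdot\|^*_{\theta_0}$ is the sum norm of the spaces $L^{r,q}$ with
$(1/r,1/q)$ on a segment. The endpoints $(\hat r_i,\hat q_i)$ of this segment satisfy
$\hat r_i,\hat q_i>1$ and $\frac d{2\hat r_i}+\frac1{\hat q_i}<1$.

Let $(r,q)$ be an intermediate pair, let $\|F\|_{r,q}=1$, and put
$n(t)=\|F_t\|_{L^r}$. The functions $F_i=(|F|/n)^{r/\hat r_i}n^{q/\hat q_i}$ have norm
at most $1$ in $L^{\hat r_i,\hat q_i}$. The function $|F|$ is a weighted geometric
mean of them, so $|F|\le F_1+F_2$. It therefore suffices to treat the two endpoints.

The segment from $(1/\hat r_i,1/\hat q_i)$ to $(1,1)$ crosses the critical line. This
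gives a critical pair with $r_i<\hat r_i$ and $q_i<\hat q_i$. Take $\theta$ small and
use that $Q$ is bounded. The same choice proves the last assertion.\qed

\subsection{Two probabilistic lemmas}

The first lemma is a variant of Lenglart's inequality \cite[Ch.~IV, \S4]{RY}.

\begin{Le}\label{leng}
Let $0\le X_t\le D_t+\mathcal M_t$ on $[0,T]$. Here $D\ge0$ is adapted, continuous and
increasing, and $\mathcal M$ is a continuous local martingale with $\mathcal M_0=0$.
Put $X^*=\sup_tX_t$. Then for $x,y>0$,
\[
P(X^*>x,\ D_T\le y)\le x^{-1}E(D_T\wedge y).
\]
For $s\in(0,1)$ and any random variable $N\ge0$,
\[
E(X^*\vee N)^s\le(1-s)^{-1}E\big((D_T/s)\vee N\big)^s .
\]
\end{Le}

\begin{proof}
On $\{D_0\le y\}$, stop when $D$ exceeds $y$ or $D+\mathcal M$ reaches $x$. Localize
and take expectations. This gives the first bound. With $y=sx$ it implies
\[
P(X^*\vee N>x)\le P\big((D_T/s)\vee N>x\big)+x^{-1}E(D_T\wedge sx).
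\]
Integrate against $sx^{s-1}dx$. The last term contributes $\frac s{1-s}E(D_T/s)^s$.
\end{proof}

\begin{Le}\label{sum}
Let $p>0$ and $q=2(p\vee1)$. Let $(\tau_i)$ be countably many stopping times, and let
$w_i\ge0$ be $\cF_{\tau_i}$-measurable. Let $Z_i\ge0$ satisfy
$E(Z_i^q\mid\cF_{\tau_i})\le C_q$. Then
$E(\sum w_iZ_i)^p\le CE(\sum w_i)^p$, where $C$ depends only on $p$ and $C_q$.
\end{Le}

\begin{proof}
We may assume that the family is finite, and we omit the terms with $w_i=0$. Put
$W=\sum w_i$ and $W_i=\sum_jw_j\one_{\{\tau_j\le\tau_i\}}$. Then $W_i$ is
$\cF_{\tau_i}$-measurable. Ordering the $\tau_i$ and comparing with an integral gives
$\sum w_iW_i^{b-1}\le(1\vee b^{-1})W^b$ for every $b>0$.

Take $b=(q-p)/(q-1)$. By H\"older's inequality,
\[
\Big(\sum w_iZ_i\Big)^q\le\Big(\sum w_iW_i^{b-1}\Big)^{q-1}\sum w_iW_i^{p-1}Z_i^q
\le CW^{q-p}\sum w_iW_i^{p-1}Z_i^q .
\]
Conditioning each term on $\cF_{\tau_i}$ shows that the last sum has expectation at
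most $CEW^p$. Raise the inequality to the power $p/q$, and apply H\"older's inequality
on $\Omega$.
\end{proof}

\subsection{The truncation sequence}

The corresponding lemma of \cite{DM} uses the distance to a Lipschitz boundary. We
use instead the classical Hardy inequality for superharmonic weights (see, for
example, \cite{An}).

\begin{Le}\label{trunc}
For every bounded open set $\cO$, there are Lipschitz functions
$0\le\eta_n\uparrow1$ with compact support in $\cO$ such that, for all
$\psi\in H^1_0(\cO)$,
\[
\|\psi\nabla\eta_n\|\le4\|\nabla\psi\|\quad\text{and}\quad\|\psi\nabla\eta_n\|\to0 .
\]
\end{Le}

\begin{proof}
Let $S>0$ be locally Lipschitz and superharmonic in $\cO$. Test $-\Delta S\ge0$
against $\psi^2/S$, with $\psi\in C_c^\infty(\cO)$. This gives
$\|\psi\nabla\log S\|\le2\|\nabla\psi\|$. By Fatou's lemma the bound extends to
$H^1_0(\cO)$.

Let $\cO_n\Subset\cO$ be smooth open sets increasing to $\cO$. Let
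$W\in H^1_0(\cO)$ and $W_n\in H^1_0(\cO_n)$ solve $-\Delta W=1$ and $-\Delta W_n=1$,
and extend $W_n$ by zero. Then $W_n$ is Lipschitz, and $-\Delta W_n\le1$ in $\cO$.

The function $S_n=W-W_n$ is thus nonnegative and superharmonic. It equals $W>0$
outside $\cO_n$, so it is positive in $\cO$. It decreases to $0$ and tends to $0$ in
$H^1$, because $W_n$ is the projection of $W$ onto $H^1_0(\cO_n)$. Put
$\eta_n=W_n/W$. Then
\[
\nabla\eta_n=\frac{S_n}W\big(\nabla\log W-\nabla\log S_n\big),
\]
which gives the uniform bound. The convergence holds for $\psi\in C_c^\infty(\cO)$
since $S_n\to0$ in $H^1$. It follows for all $\psi$ by density.
\end{proof}

\end{document}
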